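\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\pair}[2]{\langle#1,\,#2\rangle}
\DeclareMathOperator{\Crit}{Crit}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\title{Hurwitz correspondences contract heights on $\M_{0,N}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

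\begin{document}
\maketitle

\begin{abstract}
Thurston's pullback map on Teichm\"uller space covers a multivalued algebraic self-map of $\M_{0,N}$, called a Hurwitz correspondence. We prove that a Hurwitz correspondence contracts the Weil height exponentially along all of its orbits, with uniform constants, if and only if its orbifold is not $(2,2,2,2)$. In that case its periodic points, of all periods together, have bounded height. So do the postcritical sets of all rational maps obtained by composing twists of the underlying branched covering. The same contraction holds for arbitrary sequences of Hurwitz correspondences of bounded complexity without long Latt\`es stretches. We deduce these results from an inequality between boundary divisors on iterated Hurwitz spaces.
\end{abstract}

\section{Introduction}

Fix a finite set $\bP$ with $N\ge4$ elements, and let $\M_{0,\bP}$ be the space of injections $\bP\hookrightarrow\PP^1$ up to change of coordinates. Consider maps of degree $d\ge2$ between two $\bP$-marked lines that send marked points to marked points and are branched only over marked points. Those with given discrete data form a \emph{Hurwitz space} $\cH$. Recording the target gives a finite covering $\pi_1:\cH\to\M_{0,\bP}$, and recording the source gives a second map $\pi_2$. The multivalued map $\pi_2\circ\pi_1^{-1}$ is a \emph{Hurwitz correspondence}. An \emph{orbit} is a sequence $x_0,x_1,\ldots$ with $x_j\in\pi_2(\pi_1^{-1}(x_{j-1}))$.

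Ramadas (\cite{R18}, partly with Koch and Speyer) described the dynamical degrees of $\cH$ using the compactification $\Mbar_{0,\bP}$, following Koch and Roeder \cite{KR}. In \cite{R20} she showed that they form a nonincreasing sequence. This suggests that $\cH$ should lower the arithmetic complexity of a point. However, dynamical degrees sum over all branches of $\cH$ and concern subvarieties in general position. They do not control a given branch at a given point.

We obtain such control. For $x\in\M_{0,\bP}(\Qbar)$, let $h(x)$ be the sum of the logarithmic Weil heights of the cross-ratios of $x$, one for each four-element subset of $\bP$. We say $\cH$ is of \emph{Latt\`es type} if there is a four-element set $\bQ\subseteq\bP$ such that the maps $f\in\cH$ have only simple critical points and satisfy $f^{-1}(\bQ)=\bQ\sqcup\Crit(f)$. This is the case of orbifold $(2,2,2,2)$ in \cite{DH}. We show:

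\medskip
\noindent\textbf{Theorem \ref{thm:main}.} \textit{If $\cH$ is not of Latt\`es type, there are $C>0$ and $0<\theta<1$ such that every orbit in $\M_{0,\bP}(\Qbar)$ satisfies
$$h(x_n)\le C\theta^n\,h(x_0)+C\qquad\text{for all }n\ge0.$$
If $\cH$ is of Latt\`es type, there are no such constants.}
\medskip

There is no exceptional subvariety, and $\pi_2$ need not be dominant. In fact the correspondence may be changed at every step. It is enough that the degrees and the numbers of marked points stay bounded, and that long Latt\`es stretches do not occur (Theorem \ref{thm:chains}).

The main application is to postcritically finite maps. Let $\phi:S^2\to S^2$ be an orientation-preserving branched covering of degree at least two whose critical values lie in a finite forward-invariant set $\bP$. Thurston's pullback map for $\phi$ covers a Hurwitz correspondence (Koch, \cite{Koch}). A \emph{twisted iterate} of $\phi$ is a composite $\tau_0\circ\phi\circ\tau_1\circ\cdots\circ\phi\circ\tau_n$, where $n\ge1$ and the $\tau_i$ are orientation-preserving homeomorphisms fixing $\bP$ pointwise. Each rational map equivalent to a twisted iterate gives a periodic point of the correspondence. We obtain:

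\medskip
\noindent\textbf{Corollary \ref{cor:twists}.} \textit{Suppose the orbifold of $\phi$ is not $(2,2,2,2)$. The marked sets of the rational maps that are combinatorially equivalent, relative to $\bP$, to twisted iterates of $\phi$ form a set of bounded height in $\M_{0,\bP}(\Qbar)$. For each $e$, only finitely many of them have degree at most $e$ over $\mathbb{Q}$.}
\medskip

Benedetto, Ingram, Jones and Levy \cite{BIJL} proved that the postcritically finite maps of a \emph{fixed} degree, other than flexible Latt\`es maps, have bounded height; see also \cite{Ingram18}. In Corollary \ref{cor:twists} the degree $d^n$ is unbounded, and the bound does not depend on it. For Koch's moduli space maps, which are the inverses of certain Hurwitz correspondences, we get bounded height of preperiodic points and exponential growth of height along the other orbits that remain in the domain (Corollary \ref{cor:koch}). For endomorphisms of projective space this is Northcott's theorem \cite{Northcott}. For rational maps with indeterminacy such bounds are much more delicate; see \cite{MS}.

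Two special cases of Theorem \ref{thm:main} are accessible by earlier methods. When $N=4$, the space $\cH$ is a curve, and the problem reduces to comparing two degrees (compare \cite{Ingram19}). When $\phi$ has a periodic critical point, one can use the comparison of cotangent lines from \cite{Ionel}, which Ramadas applies to dynamical degrees in \cite{R20}. Neither method covers the general case.

The geometric statement behind our results concerns an ample divisor $\Delta$ on $\Mbar_{0,\bP}$ whose support is the boundary. Let $W$ be a space of composable $n$-tuples of covers, as in Section \ref{sec:heights}, and let $p_0$ and $p_n$ record the target and source of the composite. Away from the Latt\`es case:

\medskip
\noindent\textbf{Theorem \ref{thm:divisor}.} \textit{On a compactification of $W$, the divisor $C\theta^n\,p_0^*\Delta-p_n^*\Delta$ is $\R$-linearly equivalent to an effective divisor disjoint from $W$.}
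\medskip

This cannot be checked one boundary divisor at a time, because a Thurston obstruction can make the corresponding coefficient negative. We must use the linear relations among all of the boundary divisors. We do this in two steps. First we put weights on the marked points and define a \emph{weighted degree} that never increases from target to source. Then we show that the weighted degree can stay nearly constant for a long time only if it is nearly zero, or if the covers form a Latt\`es chain.

Several ingredients are borrowed. The weights are the curvatures of flat cone metrics as in \cite{Thurston}, and the weighted degree is modelled on the polarizations of GIT quotients of $(\PP^1)^N$ (\cite{AS}). Its monotonicity comes from taking norms of differentials, in the spirit of Faltings's isogeny lemma \cite{Faltings}. Our pairing on trees is the mutual energy of \cite{FRL}.

We do not determine the best $\theta$. Our constants depend on $N$, and we do not know whether Theorem \ref{thm:chains} has a version that is uniform in the number of marked points.

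\medskip
\noindent\textbf{Outline.} Section \ref{sec:chains} introduces chains of covers and their weightings. Section \ref{sec:trees} collects what we need about dual trees. The two steps above occupy Sections \ref{sec:monotone} and \ref{sec:strict}. In Section \ref{sec:heights} we pass to divisors and heights.

\section{Conventions}

Varieties are over $\Qbar\subseteq\mathbb{C}$, and all fields contain $\Qbar$. A \newword{marked line} $(C,\bS)$ over a field $K$ is a curve $C\cong\PP^1_K$ with a finite set $\bS\subseteq C(K)$ of at least three labeled points. A \newword{divisor on $\bS$} is a real linear combination $x=\sum x_aa$ of points of $\bS$, and $\norm{x}=\sum|x_a|$. We write $e_a$ for the local degree of a map at $a$, and $t_+=\max(t,0)$.

For a four-element set $\bQ\subseteq\bP$, fix an ordering of $\bQ$ and let $\mathrm{cr}_\bQ:\Mbar_{0,\bP}\to\Mbar_{0,\bQ}=\PP^1$ be the cross-ratio. Set
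$$\Delta=\sum_\bQ\mathrm{cr}_\bQ^*\big([0]+[1]+[\infty]\big),\qquad h(x)=\sum_\bQ h(\mathrm{cr}_\bQ(x)),$$
where the height on the right is the absolute logarithmic Weil height. The divisor $\Delta$ is ample and is supported on the boundary, and $3h$ is a height function for it. We use the standard properties of height functions from \cite[Theorem B.3.2]{HS}: up to bounded functions they are linear in the divisor, functorial, and invariant under linear equivalence, and the height for an effective divisor is bounded below off its support.

\section{Chains of covers}\label{sec:chains}

\subsection{Hurwitz spaces and chains}

A \newword{cover} $f:(C',\bP')\to(C,\bP)$ of marked lines is a map of degree at least two such that $\bP$ contains $f(\bP')$ and all branch values of $f$. Its \newword{type} consists of its degree, the map $\bP'\to\bP$, the local degrees at the points of $\bP'$, and the partition of $\deg f$ over each point of $\bP$. Covers of a given type have a fine moduli space $\cH$, a \newword{Hurwitz space}. It is smooth and quasiprojective, the target map $\pi_1:\cH\to\M_{0,\bP}$ is finite and \'etale, and the source map $\pi_2:\cH\to\M_{0,\bP'}$ is a morphism (see \cite{R18}).

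\begin{Def}
A \newword{chain} of length $n$ is a sequence of covers
$$(C_n,\bP_n)\xrightarrow{f_n}\cdots\xrightarrow{f_2}(C_1,\bP_1)\xrightarrow{f_1}(C_0,\bP_0).$$
It is \newword{bounded by $(N,d)$} if $|\bP_j|\le N$ and $\deg f_j\le d$ for all $j$. It is a \newword{Latt\`es chain} if all critical points of the $f_j$ are simple and there are four-element sets $\bQ_j\subseteq\bP_j$ with
$$f_j^{-1}(\bQ_{j-1})=\bQ_j\sqcup\Crit(f_j)\qquad(1\le j\le n).$$
An \newword{$(N,d,k)$-chain} is a chain bounded by $(N,d)$ in which no $k$ consecutive covers form a Latt\`es chain.
\end{Def}

These properties depend only on the types of the $f_j$. We always take $N\ge4$. For any chain we write
$$g_j=f_1\circ\cdots\circ f_j,\qquad \bS_j=g_j^{-1}(\bP_0)\supseteq\bP_j,\qquad x_j=[C_j,\bP_j]\in\M_{0,\bP_j}.$$
The initial segments of orbits of a Hurwitz correspondence $\cH$ are the sequences $(x_j)$ coming from chains with all $f_j\in\cH$.

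\subsection{Weightings}

\begin{Def}
A \newword{weighting} of $(C,\bP)$ is a divisor $\rho$ on $\bP$ of degree $2$ with all $\rho_a\in[0,1]$. We put $\rho_a=0$ at unmarked points, and $\sigma_a=1-\rho_a$. For $|\bQ|=4$, we write $\rho^\bQ$ for the weighting equal to $1/2$ on $\bQ$.
\end{Def}

Let $f:(C',\bP')\to(C,\bP)$ be a cover and $\rho'$ a weighting of the source. Define $\rho=\Phi_f(\rho')$ by
\begin{equation}\label{eq:Phi}
\sigma_b=\frac1{\deg f}\sum_{a\in f^{-1}(b)}\sigma'_a ,
\end{equation}
where each preimage is counted once. Then $\rho_b\in[0,1]$, and $\rho_b=0$ for $b\notin\bP$. By the Riemann--Hurwitz formula, $\rho$ has degree $2$. So $\rho$ is a weighting. The map $\Phi_f$ depends only on the type of $f$, and it multiplies distances by at most $1/\deg f$.

Weightings $\rho_0,\ldots,\rho_n$ of the lines of a chain are \newword{compatible} if $\rho_{j-1}=\Phi_{f_j}(\rho_j)$ for all $j$. Their $j$th \newword{discrepancy} is the divisor $Z_j$ on $C_j$ with coefficients
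$$(Z_j)_a=(\sigma_j)_a-e_a\,(\sigma_{j-1})_{f_j(a)}.$$
It is supported on $f_j^{-1}(\bP_{j-1})$, and it has degree zero by \eqref{eq:Phi}.

\begin{lem}\label{lem:self}
Let $\cH$ be a Hurwitz correspondence of degree $d$ on $\M_{0,\bP}$ that is not of Latt\`es type. Then every chain of covers in $\cH$ is a $(|\bP|,d,4)$-chain.
\end{lem}
\begin{proof}
Suppose four covers in $\cH$ form a Latt\`es chain. They share a map $\Phi$, and \eqref{eq:Phi} gives $\Phi(\rho^{\bQ_j})=\rho^{\bQ_{j-1}}$. Hence
$$\norm{\rho^{\bQ_0}-\rho^{\bQ_1}}\le d^{-3}\norm{\rho^{\bQ_3}-\rho^{\bQ_4}}\le1/2.$$
This forces $\bQ_0=\bQ_1$, so $\cH$ is of Latt\`es type.
\end{proof}

\begin{lem}\label{lem:flat}
Given $N,d,k$ and $\epsilon>0$, there are $t\ge1$ and $z>0$ with the following property. If an $(N,d,k)$-chain of length $t$ has compatible weightings with $\norm{Z_j}<z$ for all $j$, then some $\rho_j$ is within distance $\epsilon$ of a weighting supported on at most three points.
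\end{lem}
\begin{proof}
If not, take a counterexample for each $t$, with $z=1/t$. Up to relabeling there are finitely many types of covers, and the sets of weightings are compact. A diagonal argument gives an infinite sequence of types and compatible weightings $\rho_0,\rho_1,\ldots$ such that every $Z_j$ vanishes, every $\rho_j$ has at least four points in its support, and the first $k$ types do not form a Latt\`es chain.

Let $b\in\bP_j$. If $b$ has an unmarked iterated preimage, of local degree $e$ over $b$, then the vanishing of the discrepancies gives $1=e\,(\sigma_j)_b$. Otherwise \eqref{eq:Phi} gives $(\sigma_j)_b\le N2^{-i}$ for every $i$, so $(\sigma_j)_b=0$. Thus each nonzero coefficient of $\rho_j$ is at least $1/2$, and so $\rho_j=\rho^{\bQ_j}$ for some $\bQ_j$.

Now use $Z_j=0$ again. A point $a$ over $\bQ_{j-1}$ has $(\sigma_j)_a=e_a/2$. So either $a\in\bQ_j$ and $e_a=1$, or $a\notin\bQ_j$ and $e_a=2$. Any other point has $(\sigma_j)_a=e_a$, so it is unramified and not in $\bQ_j$. The first $k$ types therefore form a Latt\`es chain, a contradiction.
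\end{proof}

\section{Metric dual trees}\label{sec:trees}

\subsection{One valuation}

Let $v$ be a discrete valuation of $K$ that is trivial on $\Qbar$, and let $(C,\bS)$ be a marked line over $K$. Let $T=T_v(\bS)$ be the dual tree of the special fiber of its stable model. We give the edge of a node $xy=t$ the length $v(t)$. Each point of $\bS$ is attached to a vertex. The \newword{flags} at a vertex $u$ are the edges and marked points attached to it, and $|u|$ denotes their number.

A \newword{measure} on $T$ is a real linear combination of vertices. A divisor on $\bS$ defines a measure by attachment. For a function $V$ on $T$ and a measure $y$, write $V(y)=\sum_uy_uV(u)$. A point $\xi$ in the interior of an edge cuts $T$ into two \newword{sides}. For measures $x,y$ of mass zero, set
$$\pair xy_v=\int_Tx(B)\,y(B)\,d\xi,$$
where $B$ is either side of $\xi$. If $V$ is continuous and piecewise linear, and $\partial_BV$ is its derivative at $\xi$ in the direction of $B$, then
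\begin{equation}\label{eq:parts}
\int_Ty(B)\,\partial_BV\,d\xi=V(y).
\end{equation}
This is clear when $y$ is a difference of two vertices, and follows in general by linearity. A \newword{potential} of $x$ is a continuous function $U$ with $\partial_BU=x(B)$. It exists, is unique up to a constant, and satisfies $\pair xy_v=U(y)$.

We use three standard facts.
\begin{itemize}
\item[(T1)] For distinct $a,b,a',b'\in\bS$, we have $\pair{a-b}{a'-b'}_v=v\left(\frac{(a-a')(b-b')}{(a-b')(b-a')}\right)$.
\item[(T2)] Let $\bP\subseteq\bS$ be split into two parts, each of size at least two. The length of the edge of $T_v(\bP)$ inducing this splitting (zero if there is none) is the total length of the edges of $T_v(\bS)$ inducing it.
\item[(T3)] Let $f:(C',\bS')\to(C,\bS)$ be a cover with $\bS'=f^{-1}(\bS)$. It induces a map $f:T'\to T$ of dual trees that takes vertices to vertices and edges onto edges, and respects the attachment of marked points. Each vertex and flag of $T'$ has a positive integer degree, which is $e_a$ for a marked point $a$. An edge of degree $e$ is stretched by the factor $e$. The degrees of the vertices over a given vertex add up to $\deg f$. The degrees of the flags at $u'$ over a given flag at $f(u')$ add up to $\deg u'$. Finally, $|u'|-2=(\deg u')(|f(u')|-2)$.
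\end{itemize}
Fact (T3) says that, after a finite base change, $f$ specializes to an admissible cover (\cite{HM}; see \cite{CMR} for the metric statement). Its last assertion is the Riemann--Hurwitz formula on a component of the special fiber.

In the situation of (T3), define $f^*u=\sum_{f(u')=u}(\deg u')\,u'$ and $f_*u'=f(u')$. These operations agree with pullback and pushforward of divisors, and $f_*f^*=\deg f$. The \newword{lifts} of $\xi$ are its preimages $\eta\in T'$, and $\deg\eta$ is the degree of the edge containing $\eta$. Set $\omega=\sum_u(|u|-2)\,u$, and define $\omega'$ on $T'$ in the same way. Then $f^*\omega=\omega'$. If $X$ is a connected piece of $T$ cut out by $t$ points in distinct edges, counting flags gives
\begin{equation}\label{eq:omega}
\omega(X)=|\bS\cap X|+t-2.
\end{equation}

\begin{lem}\label{lem:harmonic}
In the situation of \textup{(T3)}, let $B$ be a side of $\xi\in T$.
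\begin{itemize}
\item[(i)] Let $X$ be a component of $f^{-1}(B)$, and let $\deg X$ be the sum of the degrees of the lifts of $\xi$ bounding it. Then $(f^*y)(X)=(\deg X)\,y(B)$ for every measure $y$.
\item[(ii)] Let $\eta$ be a lift of $\xi$, and let $B'$ be the side of $\eta$ that lies over $B$ near $\eta$. If $y$ has mass zero, then $(f^*y)(B')=(\deg\eta)\,y(B)$.
\item[(iii)] If $U$ is a potential of $y$, then $U\circ f$ is a potential of $f^*y$. Consequently $\pair{x'}{f^*y}_v=\pair{f_*x'}y_v$ for $x'$ and $y$ of mass zero.
\end{itemize}
\end{lem}
\begin{proof}
Let $u$ be an endpoint of an edge $e$ of $T$. For any set $X$ of vertices of $T'$, the number $(f^*u)(X)$ is the sum of the degrees of those edges over $e$ whose endpoint over $u$ lies in $X$.

For $X$ as in (i), it follows that $(f^*u)(X)$ is the same for all $u\in B$, and equals $\deg X$. For $X=B'$, the only edge with exactly one endpoint in $B'$ is the one containing $\eta$. So $(f^*u)(B')$ is constant on each side of $\xi$, and is larger by $\deg\eta$ on $B$. This proves (i) and (ii).

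Part (ii) and the stretching factor give the first claim of (iii). Both pairings in (iii) then equal $U(f_*x')$.
\end{proof}

\subsection{Balanced families of valuations}

Fix a finite set of valuations $v$ as above, with real multiplicities $w_v\ge0$. Let $T(\bS)$ be the disjoint union of the trees $T_v(\bS)$. From now on a measure is a family of measures, one on each tree, and conditions on its mass are imposed on each tree. Lengths, integrals, the values $V(y)$ and the pairing $\pair xy$ are all summed over $v$ with multiplicities $w_v$.

\begin{Def}
A marked line $(C,\bS)$ is \newword{balanced} if $\sum_vw_v\,v(u)=0$ for every cross-ratio $u$ of four distinct points of $\bS$. A chain is balanced if, for every $j$, the points of $\bS_j$ are $K$-rational and $(C_j,\bS_j)$ is balanced. We write $L(\bS)$ for the length of $T(\bS)$. For a chain, we set $T_j=T(\bS_j)$ and $L_j=L(\bP_j)$.
\end{Def}

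Consecutive covers in a balanced chain again form a balanced chain.

\begin{lem}\label{lem:psi}
If $(C,\bS)$ is balanced, there are numbers $\psi_a\in[0,L(\bS)]$ such that
$$\pair xy=\sum_{a\in\bS}\psi_a\,x_a\,y_a$$
for all divisors $x,y$ of degree zero on $\bS$. If $f$ is as in \textup{(T3)} and both lines are balanced, then $\psi_a=\psi_{f(a)}/e_a$ for all $a\in\bS'$.
\end{lem}
\begin{proof}
By (T1), $\pair{a-b}{a'-b'}=0$ whenever the four points are distinct. So $\psi_a:=\pair{a-b}{a-b'}$ does not depend on the choice of distinct $b,b'\ne a$. It is the length of the set of points separating $a$ from both $b$ and $b'$, which gives the bounds. Also $\pair{a-b}{a-b}=\pair{a-b}{a-b'}+\pair{a-b}{b'-b}=\psi_a+\psi_b$. This verifies the formula for differences of points, and these span.

For the last claim, let $b=f(a)$. Choose two other points $b',b''\in\bS$ and a point $a'$ over $b'$. Then $e_a\psi_a=\pair{a-a'}{f^*(b-b'')}=\pair{b-b'}{b-b''}=\psi_b$.
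\end{proof}

\begin{cor}\label{cor:hull}
In a balanced chain with $|\bP_j|\le N$, the set of $\xi\in T_j$ having points of $\bP_j$ on both sides has length at most $2NL_0$. In particular, $L_j\le2NL_0$.
\end{cor}
\begin{proof}
Fix $a\in\bP_j$. The points separating $a$ from $a'\in\bP_j$ have length $\psi_a+\psi_{a'}$, computed on $(C_j,\bS_j)$. By Lemma \ref{lem:psi} this is at most $2L_0$. Sum over $a'$, and use (T2) for the last claim.
\end{proof}

\section{Hurwitz correspondences do not increase weighted degrees}\label{sec:monotone}

Let $\rho$ be a weighting of a balanced marked line $(C,\bS)$. Regard $\sigma=1-\rho$ as a divisor on $\bS$, and put $\kappa=\sigma-\omega$. By \eqref{eq:omega}, $\kappa$ has mass zero and
$$\kappa(B)=1-\rho(B)$$
for every side $B$. Let $G$ be the potential of $\kappa$ whose minimum on each tree is $0$.

\begin{Def}
The \newword{weighted degree} of $(C,\bS,\rho)$ is
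$$c(\bS,\rho)=\sigma_a\psi_a-G(a),\qquad a\in\bS.$$
\end{Def}

This does not depend on $a$. Indeed, $\kappa$ and the divisor $a+b-\rho$ agree on every side containing exactly one of $a$ and $b$. So
$$G(a)-G(b)=\pair{\kappa}{a-b}=\pair{a+b-\rho}{a-b}=\sigma_a\psi_a-\sigma_b\psi_b.$$

\begin{lem}\label{lem:c}
The weighted degree has the following properties.
\begin{itemize}
\item[(i)] If $\rho$ is supported on $\bP\subseteq\bS$ with $|\bP|\ge3$, then $c(\bS,\rho)=c(\bP,\rho)$.
\item[(ii)] $|c(\bS,\rho)|\le L(\bS)$, and $|c(\bS,\rho)-c(\bS,\rho')|\le\norm{\rho-\rho'}\,L(\bS)$.
\item[(iii)] If $\rho$ is supported on at most three points, then $c(\bS,\rho)=0$.
\item[(iv)] $c(\bS,\rho^\bQ)=L(\bQ)/6$. Consequently $L(\bS)\le6\sum_{\bQ\subseteq\bS}c(\bS,\rho^\bQ)$.
\end{itemize}
\end{lem}
\begin{proof}
Fix distinct $a,b,b'\in\bS$, and for each $\xi$ let $B$ be the side not containing $a$. Two disjoint sides cannot both have weight greater than $1$. So on each tree, the edges with $\rho(B)>1$ form a path starting at the vertex of $a$. As we move away from $a$, the function $G$ decreases along this path and nowhere else. Its minimum is thus attained at the end of the path, and
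\begin{equation}\label{eq:Ga}
G(a)=\int(\rho(B)-1)_+\,d\xi.
\end{equation}
Therefore
$$c(\bS,\rho)=\int\Big((1-\rho_a)\,\mathbf 1_{\{b,b'\in B\}}-(\rho(B)-1)_+\Big)\,d\xi,$$
which gives (ii).

For (i), take $a,b,b'\in\bP$. The integrand depends only on $B\cap\bP$, and it vanishes if $|B\cap\bP|\le1$ or $B\cap\bP=\bP\smallsetminus\{a\}$. Now apply (T2). Part (iii) follows, because a tree with three marked points has no edges.

For (iv), take $a,b,b'\in\bQ$. The integrand is $1/2$ if $B\cap\bQ=\{b,b'\}$ and $0$ otherwise. So each of the three splittings of $\bQ$ into pairs contributes $2c(\bS,\rho^\bQ)$ to $L(\bQ)$. Finally, every edge of $T(\bS)$ splits some $\bQ$ into pairs.
\end{proof}

\begin{prop}\label{prop:monotone}
Let $f:(C',\bS')\to(C,\bS)$ be a cover of balanced marked lines with $\bS'=f^{-1}(\bS)$. Let $\rho=\Phi_f(\rho')$, and let $G',G$ and $c',c$ be the associated potentials and weighted degrees. Then $c'\le c$. Moreover, for every probability measure $y$ on $T(\bS)$,
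\begin{equation}\label{eq:drop}
\frac{G'(f^*y)}{\deg f}=G(y)+c-c'.
\end{equation}
\end{prop}
\begin{proof}
By \eqref{eq:Phi} and $\omega'=f^*\omega$, we have $f_*\kappa'=(\deg f)\,\kappa$. For vertices $u_1,u_2$ of one tree $T_v(\bS)$, Lemma \ref{lem:harmonic}(iii) gives
$$\frac{\pair{\kappa'}{f^*(u_1-u_2)}_v}{\deg f}=\pair\kappa{u_1-u_2}_v.$$
So on that tree, the function $u\mapsto G'_v(f^*u)/\deg f$ equals $G_v+\delta_v$ for a constant $\delta_v$. Evaluating at a vertex where $G_v$ vanishes shows that $\delta_v\ge0$.

It remains to identify $\delta=\sum_vw_v\delta_v$ with $c-c'$. Fix $b\in\bS$, and average the definition of $c'$ over $a\in f^{-1}(b)$ with multiplicities $e_a$. Using Lemma \ref{lem:psi} and \eqref{eq:Phi},
\[c'=\frac1{\deg f}\sum_{a\in f^{-1}(b)}\sigma'_a\,e_a\psi_a-\frac{G'(f^*b)}{\deg f}=\sigma_b\psi_b-G(b)-\delta=c-\delta.\qedhere\]
\end{proof}

\section{Weighted degrees tend to zero}\label{sec:strict}

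In this section we consider a balanced chain bounded by $(N,d)$, with compatible weightings $\rho_j$. Let $G_j$ be the potential on $T_j$ associated to $\rho_j$. Let
$$c_j=c(\bS_j,\rho_j)=c(\bP_j,\rho_j).$$
The numbers $c_j$ are nonincreasing by Proposition \ref{prop:monotone}. Like $L_j$ and $Z_j$, they are unchanged when we pass to a subchain. Our goal is:

\begin{prop}\label{prop:key}
Given $N,d$ and $\epsilon>0$, there are $m\ge1$ and $\Lambda>0$ such that every such chain of length $m$ with $Z_m\ne0$ satisfies
$$c_m\le\epsilon L_0+\frac{\Lambda}{\norm{Z_m}}\,(c_0-c_m).$$
\end{prop}

We will bound $c_j$ in terms of how far a certain measure $\mu_j$ is spread out over $T_j$. Keeping $\mu_j$ spread out for a long time requires the preimages of some sides to break into many components. This turns out to be incompatible with $c_0-c_m$ being small.

\subsection{The measures $\mu_j$}

On each tree of $T_0$ choose a vertex where $G_0$ vanishes, and let $o$ be the resulting probability measure. Set
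$$\mu_j=g_j^*o/\deg g_j.$$
Then $(f_j)_*\mu_j=\mu_{j-1}$, and induction using \eqref{eq:drop} gives
\begin{equation}\label{eq:Gmu}
G_j(\mu_j)=c_0-c_j.
\end{equation}

\begin{lem}\label{lem:energy}
Let $\alpha,\beta$ be effective divisors of degree one on $\bS_j$. Then
$$\Big|\pair{\alpha-\mu_j}{\beta-\mu_j}-\sum_a\psi_a\alpha_a\beta_a\Big|\le3\cdot2^{-j}L_0.$$
\end{lem}
\begin{proof}
Write $g=g_j$, $\mu=\mu_j$ and $D=\deg g\ge2^j$. Fix $b\in\bP_0$ and let $\nu=g^*b/D$. We have
$$\pair{\alpha-\mu}{\beta-\mu}=\pair{\alpha-\nu}{\beta-\nu}+\pair{\alpha-\nu}{\nu-\mu}+\pair{\nu-\mu}{\beta-\mu}.$$
By Lemma \ref{lem:harmonic}(iii), the last two terms are $\pair{g_*\alpha-b}{b-o}/D$ and $\pair{b-o}{g_*\beta-o}/D$. Each is at most $L_0/D$ in absolute value.

By Lemma \ref{lem:psi}, $\psi_a\nu_a=\psi_b/D$ for $a\in g^{-1}(b)$. So the first term is
$$\sum_a\psi_a\alpha_a\beta_a-\frac{\psi_b}D\sum_{a\in g^{-1}(b)}(\alpha_a+\beta_a-\nu_a).$$
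The last sum lies in $[-1,1]$, and $0\le\psi_b\le L_0$.
\end{proof}

For $\eta\in T_j$ with side $B$, define
$$\chi_j(\eta)=\mu_j(B)\big(\rho_j(B)-\mu_j(B)\big)-(\rho_j(B)-1)_+.$$
The expression $s(r-s)-(r-1)_+$ is invariant under $(s,r)\mapsto(1-s,2-r)$, so either side may be used. One side has weight at most $1$. Thus
\begin{equation}\label{eq:chi}
\chi_j(\eta)\le1/4,\qquad\text{and}\qquad\chi_j(\eta)\le\mu_j(B)\,\rho_j(B)\ \text{ for either side $B$.}
\end{equation}

\begin{lem}\label{lem:spread}
We have $c_j\le\int_{T_j}\chi_j+9\cdot2^{-j}L_0$.
\end{lem}
\begin{proof}
Fix $a\in\bP_j$, and let $B$ denote the side not containing $a$. Then
$$\int\mu_j(B)\big(\rho_j(B)-\mu_j(B)\big)=\pair{a-\mu_j}{a-\mu_j}-2\pair{a-\mu_j}{\tfrac12\rho_j-\mu_j}.$$
By Lemma \ref{lem:energy}, the right side is within $9\cdot2^{-j}L_0$ of $(\sigma_j)_a\psi_a$. Subtract \eqref{eq:Ga}.
\end{proof}

Now suppose $Z_m\ne0$. Write $Z_m=\frac12\norm{Z_m}(\alpha-\beta)$, where $\alpha$ and $\beta$ are effective divisors of degree one with disjoint supports. Together these supports contain at most $dN$ points. For $\eta\in T_m$ with side $B$, set
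$$\gamma(\eta)=\min\big\{|\mu_m(B)-\alpha(B)|,\ |\mu_m(B)-\beta(B)|\big\}.$$
Again either side may be used.

\begin{lem}\label{lem:gamma}
We have $\displaystyle\int_{T_m}\gamma^2\le3\cdot2^{-m}L_0+\frac{4(c_0-c_m)}{\norm{Z_m}}$.
\end{lem}
\begin{proof}
Write $\mu=\mu_m$. Let $\kappa_j$ be the measure $\kappa$ on $T_j$ associated to $\rho_j$. Since $\omega$ is compatible with pullback, $Z_m=\kappa_m-f_m^*\kappa_{m-1}$ as measures. So
$$U=\frac2{\norm{Z_m}}\,(G_m-G_{m-1}\circ f_m)$$
is a potential of $\alpha-\beta$. Put $V=|U|$ and $y=\frac12(\alpha+\beta)-\mu$.

Away from finitely many points, $\partial_BV=\pm(\alpha-\beta)(B)$. The two numbers $y(B)\pm\frac12\partial_BV$ are therefore $(\alpha-\mu)(B)$ and $(\beta-\mu)(B)$, in some order. Hence
$$\gamma^2\le\big(y(B)-\tfrac12\partial_BV\big)^2=(\alpha-\mu)(B)\,(\beta-\mu)(B)-y(B)\,\partial_BV+\tfrac12(\partial_BU)^2.$$
Integrating with \eqref{eq:parts} gives
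$$\int\gamma^2\le\pair{\alpha-\mu}{\beta-\mu}+V(\mu)-\tfrac12V(\alpha+\beta)+\tfrac12U(\alpha-\beta).$$
The last two terms have nonpositive sum, because $V=|U|$. The first is at most $3\cdot2^{-m}L_0$ by Lemma \ref{lem:energy}, since $\alpha$ and $\beta$ have disjoint supports. Finally, the $G_j$ are nonnegative, so \eqref{eq:Gmu} gives
\[V(\mu)\le\frac2{\norm{Z_m}}\big(G_m(\mu_m)+G_{m-1}(\mu_{m-1})\big)\le\frac{4(c_0-c_m)}{\norm{Z_m}}.\qedhere\]
\end{proof}

\subsection{Counting components}

Write $m=n+r$ with $r\ge1$. For $0\le j\le r$, let
$$q_j=f_{n+1}\circ\cdots\circ f_{n+j}:T_{n+j}\to T_n.$$
Fix a point $\xi$ in the interior of an edge of $T_n$. For $\eta\in q_j^{-1}(\xi)$, we write $\deg\eta$ for its degree under $q_j$. Define
$$I(\xi)=\sum_{j=1}^r\ \sum_{\eta\in q_j^{-1}(\xi)}\frac{\chi_{n+j}(\eta)}{\deg\eta}.$$
Since edges are stretched by their degrees, we have
\begin{equation}\label{eq:I}
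\int_{T_n}I=\sum_{j=1}^r\int_{T_{n+j}}\chi_{n+j}.
\end{equation}
Also $I(\xi)\le rd^r/4$, by \eqref{eq:chi}.

Choose a side $A$ of $\xi$ with $\mu_n(A)\ge1/2$, and let $A'$ be the other side. Call the components of $q_j^{-1}(A)$ \newword{heavy}, and let $s_j(\xi)$ be their number. Then $1=s_0\le s_1\le\cdots\le s_r$. By Lemma \ref{lem:harmonic}(i), each heavy component of $T_m$ has $\mu_m$-measure at least $d^{-r}/2$. Set $R=4dN$.

\begin{lem}\label{lem:count}
The following hold.
\begin{itemize}
\item[(i)] If one side of $\xi$ contains no point of $\bP_n$, then $I(\xi)\le0$.
\item[(ii)] If $s_r(\xi)\le R$, then $I(\xi)\le R^2+2$.
\item[(iii)] If $s_r(\xi)>R$, then $\gamma(\eta)\ge d^{-r}/4$ for some $\eta\in q_r^{-1}(\xi)$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Let $B$ be that side, and let $X$ be a component of $q_j^{-1}(B)$, with $t$ boundary points. The branch values of $q_j$ lie in $\bP_n$, so $|\bS_{n+j}\cap X|=(\deg X)|\bS_n\cap B|$. Applying Lemma \ref{lem:harmonic}(i) to $\omega$ and using \eqref{eq:omega}, we get $t-2=-\deg X$. So $t=1$, and $X$ is a side of a lift of $\xi$. It contains no point of $\bP_{n+j}$. Thus every lift has a side of weight zero, and \eqref{eq:chi} gives $I(\xi)\le0$.

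\smallskip
(ii) Each $\eta\in q_j^{-1}(\xi)$ bounds exactly one heavy component. Let $B_\eta$ be the side of $\eta$ opposite to that component. Call $\eta$ \emph{separating} if $B_\eta$ contains a heavy component, and \emph{terminal} otherwise.

If $\eta$ is terminal, then $B_\eta$ is a component of $q_j^{-1}(A')$ whose only boundary point is $\eta$. So $\mu_{n+j}(B_\eta)\le2^{-j}\deg\eta$, by Lemma \ref{lem:harmonic}(i). For fixed $j$ these sides are disjoint, so their weights add up to at most $2$. By \eqref{eq:chi}, the terminal lifts contribute at most $\sum_{j\ge1}2\cdot2^{-j}=2$ to $I(\xi)$.

For fixed $j$, there are fewer than $2R$ separating lifts. To see this, form the tree whose vertices are the components of $q_j^{-1}(A)$ and $q_j^{-1}(A')$ and whose edges are the lifts of $\xi$. Delete its leaves that are not heavy. If $E$ edges remain, then $E+1-s_j$ vertices that are not heavy remain. These are pairwise nonadjacent and have valence at least two. So $E\ge2(E+1-s_j)$, that is, $E\le2s_j-2$.

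We claim that if $s_j=s_{j-1}$, then $f=f_{n+j}$ sends each separating lift $\eta\in q_j^{-1}(\xi)$ to a separating lift, with local degree $\deg f$. Indeed, in this case each heavy component of $T_{n+j-1}$ has connected preimage. Take heavy components $X_1$ and $X_2$ on opposite sides of $\eta$, and vertices $u_i\in f(X_i)$. The measure $f^*(u_1-u_2)$ gives mass $\pm\deg f$ to the sides of $\eta$. By Lemma \ref{lem:harmonic}(ii), $f(\eta)$ separates $u_1$ from $u_2$, and the local degree of $f$ at $\eta$ is $\deg f$.

There are no separating lifts when $j=0$. So a separating $\eta\in q_j^{-1}(\xi)$ has $\deg\eta\ge2^{j-i}$, where $i\le j$ is the largest index with $s_i>s_{i-1}$. There are fewer than $R$ indices at which $s_i$ increases. The separating lifts therefore contribute at most $\frac14\cdot2R\cdot R\sum_{l\ge0}2^{-l}=R^2$.

\smallskip
(iii) Choose a root vertex in the tree of $T_m$ lying over $\xi$. For each heavy component $X$ not containing the root, let $\eta_X$ be its boundary point nearest the root. Let $B_X\supseteq X$ be the side of $\eta_X$ away from the root. This gives at least $R$ distinct sides, any two of which are nested or disjoint.

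Let $\Sigma$ be the union of the supports of $\alpha$ and $\beta$. If some $B_X$ contains no point of $\Sigma$, then $\gamma(\eta_X)=\mu_m(B_X)\ge d^{-r}/2$ and we are done. Otherwise the sets $B_X\cap\Sigma$ are nonempty, and any two are nested or disjoint. So at most $2|\Sigma|-1<R/2$ different sets occur. Three of the sides thus meet $\Sigma$ in the same set, and they are nested:
$$B_{X_1}\supsetneq B_{X_2}\supsetneq B_{X_3}.$$
We have $X_1\subseteq B_{X_1}\smallsetminus B_{X_2}$ and $X_2\subseteq B_{X_2}\smallsetminus B_{X_3}$. So the three numbers $\mu_m(B_{X_i})$ differ pairwise by at least $d^{-r}/2$. On the other hand, $\alpha(B_{X_i})$ and $\beta(B_{X_i})$ do not depend on $i$. Each of these two values is at distance less than $d^{-r}/4$ from at most one of the three numbers. Hence $\gamma(\eta_{X_i})\ge d^{-r}/4$ for some $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
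Let $\ell$ be the length of the set of $\xi\in T_n$ with $s_r(\xi)>R$. For such $\xi$, Lemma \ref{lem:count}(iii) gives $\sum_{\eta\in q_r^{-1}(\xi)}\gamma(\eta)^2/\deg\eta\ge d^{-3r}/16$. So
$$\ell\le16d^{3r}\int_{T_m}\gamma^2.$$
By Lemma \ref{lem:count}(i),(ii) and Corollary \ref{cor:hull},
$$\int_{T_n}I\le2N(R^2+2)L_0+\frac{rd^r}4\,\ell.$$
By monotonicity, Lemma \ref{lem:spread} and \eqref{eq:I},
$$r\,c_m\le\sum_{j=1}^rc_{n+j}\le\int_{T_n}I+9r\cdot2^{-n}L_0.$$
Combining these inequalities with Lemma \ref{lem:gamma} yields
$$c_m\le\left(\frac{2N(R^2+2)}r+\frac{12d^{4r}+9}{2^n}\right)L_0+\frac{16d^{4r}}{\norm{Z_m}}\,(c_0-c_m).$$
Choose first $r$ and then $n$ so that the coefficient of $L_0$ is at most $\epsilon$. Take $m=n+r$ and $\Lambda=16d^{4r}$.
\end{proof}

\subsection{Contraction of length}

\begin{thm}\label{thm:length}
Given $N,d,k$, there is $\theta\in(0,1)$ such that every balanced $(N,d,k)$-chain of length $n$ satisfies $L_n\le4N\theta^nL_0$.
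\end{thm}
\begin{proof}
Let $\epsilon=1/\big(36N\binom N4\big)$. Take $m,\Lambda$ from Proposition \ref{prop:key} and $t,z$ from Lemma \ref{lem:flat}. Choose an integer $s\ge\Lambda/(zN\epsilon)$, and set $n_1=s(m+t)$. We first show that a chain of length $n_1$ has $L_{n_1}\le L_0/2$.

Fix a four-element set $\bQ\subseteq\bP_{n_1}$. (If there is none, then $L_{n_1}=0$.) Use the compatible weightings determined by $\rho_{n_1}=\rho^\bQ$. By Lemma \ref{lem:c} and Proposition \ref{prop:monotone},
$$0\le c_{n_1}\le\cdots\le c_0\le L_0.$$
So there is an index $i$ with $c_i-c_{i+m+t}\le L_0/s$.

\smallskip
\noindent\textit{Case 1. $\norm{Z_j}\ge z$ for some $j$ with $i+m<j\le i+m+t$.}

Apply Proposition \ref{prop:key} to the subchain from $C_j$ to $C_{j-m}$. With Corollary \ref{cor:hull}, we get
$$c_j\le\epsilon L_{j-m}+\frac{\Lambda L_0}{zs}\le3N\epsilon L_0.$$

\noindent\textit{Case 2. There is no such $j$.}

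By Lemma \ref{lem:flat}, some $\rho_j$ is within $\epsilon$ of a weighting supported on at most three points. Lemma \ref{lem:c}(ii),(iii) and Corollary \ref{cor:hull} give $c_j\le\epsilon L_j\le2N\epsilon L_0$.

\smallskip
In both cases $c(\bP_{n_1},\rho^\bQ)=c_{n_1}\le c_j\le3N\epsilon L_0$. Summing over $\bQ$ and using Lemma \ref{lem:c}(iv) gives $L_{n_1}\le L_0/2$.

For general $n$, apply this to consecutive subchains of length $n_1$, and apply Corollary \ref{cor:hull} to the remainder. We obtain $L_n\le2N\cdot2^{-\lfloor n/n_1\rfloor}L_0$. So $\theta=2^{-1/n_1}$ works.
\end{proof}

\section{Heights along orbits of Hurwitz correspondences}\label{sec:heights}

\subsection{An inequality of divisors}

Chains of length $n$ with given types are parametrized by a fibered product of Hurwitz spaces, which is finite and \'etale over $\M_{0,\bP_0}$. The cardinality of $\bS_n$ is determined by the types. Labeling its points therefore gives a further finite \'etale cover. We call a connected component $W$ of this cover a \newword{chain space}. Over $W$ the points of each $\bS_j$ are disjoint sections, so their cross-ratios are units on $W$. There are maps $p_j:W\to\M_{0,\bP_j}$ sending a chain to $x_j$.

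By resolution of singularities, $W$ has a smooth projective compactification $Y$ such that $Y\smallsetminus W$ is a divisor and each $p_j$ extends to a morphism $Y\to\Mbar_{0,\bP_j}$. Fix any such $Y$.

\begin{thm}\label{thm:divisor}
Given $N,d,k$, there are $C>0$ and $\theta\in(0,1)$ with the following property. For every $n$ and every chain space $W$ of $(N,d,k)$-chains of length $n$, the divisor
$$C\theta^n\,p_0^*\Delta-p_n^*\Delta$$
is $\R$-linearly equivalent to an effective $\R$-divisor supported on $Y\smallsetminus W$.
\end{thm}
\begin{proof}
Take $\theta$ from Theorem \ref{thm:length} and $C=4N\binom N4$. Let $v_1,\ldots,v_l$ be the valuations of $K=\Qbar(W)$ given by the components of $Y\smallsetminus W$. The divisor in question is supported on these components. Let $b\in\R^l$ be its vector of coefficients. Let $\mathcal U\subseteq\R^l$ be the span of the divisors of units on $W$.

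Suppose $w\in\R_{\ge0}^l$ is orthogonal to $\mathcal U$. Then the generic chain over $K$ is balanced for the multiplicities $w$. The coefficient of $p_j^*\Delta$ at $v$ is the sum, over four-element sets $\bQ\subseteq\bP_j$, of the length of $T_v(\bQ)$. By (T2), it lies between the length of $T_v(\bP_j)$ and $\binom N4$ times that length. Hence
$$b\cdot w\ge C\theta^nL_0-\binom N4L_n\ge0$$
by Theorem \ref{thm:length}. So $b$ lies in the cone dual to $\R_{\ge0}^l\cap\mathcal U^\perp$. By Farkas's lemma, this dual cone is $\R^l_{\ge0}+\mathcal U$.
\end{proof}

\begin{cor}\label{cor:subvarieties}
With notation as above, let $X\subseteq Y$ be an irreducible subvariety of dimension $e$ that meets $W$. Set $d_i=X\cdot(p_n^*\Delta)^i\cdot(p_0^*\Delta)^{e-i}$. Then $d_{i+1}\le C\theta^nd_i$ for $0\le i<e$.
\end{cor}
\begin{proof}
The effective divisor of Theorem \ref{thm:divisor} does not contain $X$, and $p_0^*\Delta$ and $p_n^*\Delta$ are nef.
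\end{proof}

\subsection{Contraction of heights}

\begin{thm}\label{thm:chains}
Given $N,d,k$, there are $C>0$ and $\theta\in(0,1)$ such that every $(N,d,k)$-chain of length $n$ over $\Qbar$ satisfies
$$h(x_n)\le C\theta^n\,h(x_0)+C.$$
\end{thm}
\begin{proof}
Let $C_0,\theta_0$ be the constants of Theorem \ref{thm:divisor}, and fix $n_2$ with $C_0\theta_0^{n_2}\le1/2$. Up to relabeling, there are finitely many chain spaces of $(N,d,k)$-chains of length at most $n_2$. Every such chain over $\Qbar$ comes from a point of one of them. The height for an effective divisor supported on $Y\smallsetminus W$ is bounded below on $W(\Qbar)$. So there is a constant $C_1\ge0$ such that
$$h(x_j)\le C_0\theta_0^j\,h(x_0)+C_1$$
for all $(N,d,k)$-chains of length $j\le n_2$.

Applying this to consecutive subchains of length $n_2$ gives $h(x_{in_2})\le2^{-i}h(x_0)+2C_1$. Applying it once more to the remainder gives
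\[h(x_n)\le C_0\,2^{-\lfloor n/n_2\rfloor}h(x_0)+(2C_0+1)C_1.\qedhere\]
\end{proof}

\begin{thm}\label{thm:main}
Let $\cH$ be a Hurwitz correspondence of degree $d\ge2$ on $\M_{0,\bP}$. If $\cH$ is not of Latt\`es type, there are $C>0$ and $0<\theta<1$ such that every orbit in $\M_{0,\bP}(\Qbar)$ satisfies
$$h(x_n)\le C\theta^n\,h(x_0)+C\qquad\text{for all }n\ge0.$$
If $\cH$ is of Latt\`es type, there are no such constants.
\end{thm}
\begin{proof}
The first statement follows from Lemma \ref{lem:self} and Theorem \ref{thm:chains}.

Suppose $\cH$ is of Latt\`es type, with four-element set $\bQ$. Each $f\in\cH$ lifts to a map of degree $d$ between the genus one double covers branched along $\bQ$. Set $\lambda_n=\mathrm{cr}_\bQ(x_n)$. For fixed $n$, the $j$-invariants of $\lambda_0$ and $\lambda_n$ then lie on one of finitely many modular curves, on each of which the two projections have the same degree. By quasi-equivalence of heights on curves (\cite[Proposition B.3.5]{HS}), $h(\lambda_n)/h(\lambda_0)\to1$ as $h(\lambda_0)\to\infty$.

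Let one point of $\bQ$ run through large integers while the other marked points of $x_0$ stay fixed. Then $h(x_0)\le\binom N4h(\lambda_0)+O(1)$, where $N=|\bP|$, and $h(x_n)\ge h(\lambda_n)$. The inequality of the theorem would give $1\le C\theta^n\binom N4$ for every $n$, which is absurd.
\end{proof}

\subsection{Periodic points and twisted iterates}

A point $x$ is \newword{periodic} for $\cH$ if some orbit has $x_0=x_n=x$ with $n\ge1$.

\begin{cor}\label{cor:periodic}
Suppose $\cH$ is not of Latt\`es type.
\begin{itemize}
\item[(i)] The periodic points of $\cH$ in $\M_{0,\bP}(\mathbb C)$ are algebraic and have bounded height.
\item[(ii)] For every $e$ there is a finite set $\mathcal A_e\subseteq\M_{0,\bP}(\Qbar)$ with the following property. Every infinite orbit consisting of points of degree at most $e$ over $\mathbb Q$ eventually stays in $\mathcal A_e$.
\end{itemize}
\end{cor}
\begin{proof}
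Algebraicity is a form of Thurston rigidity (\cite{DH}), and it also follows from our results. Suppose the locus $p_0=p_n$ in a chain space contained a curve. Repeating each of its chains $i$ times gives a curve in a chain space of length $in$ on which $p_0=p_{in}$. The map $p_0$ is finite on the chain space, so in Corollary \ref{cor:subvarieties} we would have $d_1=d_0>0$. This is impossible for large $i$. So the locus is finite, and it is defined over $\Qbar$.

For a periodic point $x$, Theorem \ref{thm:main} gives $h(x)\le C\theta^nh(x)+C$ for arbitrarily large $n$. So $h(x)\le C$. For (ii), let $\mathcal A_e$ be the set of points of degree at most $e$ and height at most $C+1$. It is finite by Northcott's theorem.
\end{proof}

\begin{cor}\label{cor:twists}
Let $\phi:(S^2,\bP)\to(S^2,\bP)$ be as in the introduction, and suppose its orbifold is not $(2,2,2,2)$. The marked sets of the rational maps that are combinatorially equivalent, relative to $\bP$, to twisted iterates of $\phi$ form a set of bounded height in $\M_{0,\bP}(\Qbar)$. For each $e$, only finitely many of them have degree at most $e$ over $\mathbb{Q}$.
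\end{cor}
\begin{proof}
Let $\cH$ be the Hurwitz space of covers with the same type as $\phi$. It is not of Latt\`es type. A rational map equivalent to $\tau_0\circ\phi\circ\tau_1\circ\cdots\circ\phi\circ\tau_n$ gives a complex structure on $(S^2,\bP)$ that this composite pulls back to itself, up to isotopy relative to $\bP$. Pull this structure back one factor at a time. Each $\tau_i$ leaves its point of $\M_{0,\bP}$ unchanged, and each $\phi$ becomes a cover in $\cH$. So the marked set is a periodic point of $\cH$, and Corollary \ref{cor:periodic} applies.
\end{proof}

Finally, suppose $\pi_2$ is injective on a connected component $\Gamma$ of $\cH$. It is then an open embedding, and $g=\pi_1\circ\pi_2^{-1}:\pi_2(\Gamma)\to\M_{0,\bP}$ is the \newword{moduli space map} of \cite{Koch}. The rational maps studied in \cite{KR} are of this form.

\begin{cor}\label{cor:koch}
Let $g$ be a moduli space map for a Hurwitz correspondence that is not of Latt\`es type, and let $C,\theta$ be as in Theorem \ref{thm:main}. Let $x$ be an algebraic point whose forward $g$-orbit lies in $\pi_2(\Gamma)$. If $x$ is preperiodic, then $h(x)\le C$. Otherwise
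$$\liminf_{n\to\infty}h(g^n(x))^{1/n}\ge1/\theta>1.$$
\end{cor}
\begin{proof}
The sequence $g^n(x),g^{n-1}(x),\ldots,x$ is an initial segment of an orbit of $\cH$. So
$$h(x)-C\le C\theta^n\,h(g^n(x)).$$
If $x$ is preperiodic, the right side tends to zero. If not, its $g$-orbit is an infinite set of points defined over one number field. By Northcott's theorem, it contains a point of height greater than $C$. Apply the inequality to that point.
\end{proof}

\end{document}
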